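\documentclass[11pt, reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\EndProof}{\hfill $\square$\medskip}
\newcommand{\wt}{\widetilde}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\ram}{\mathrm{ram}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\w}{\mathrm{w}}
\newcommand{\tm}{\mathrm{t}}
\newcommand{\diag}{\mathrm{diag}}

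\begin{document}
\title{Hecke Algebras on Covers of Non-Split $p$-adic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\wt G$ be the $n$-fold cover of an isotropic, absolutely almost simple, simply-connected group $G$ over a non-archimedean local field. We construct a genuine representation of the inverse image of an Iwahori subgroup, prove that it is a type, and identify its Hecke algebra with the Iwahori-Hecke algebra of an explicit linear group $G'$. This gives a local Shimura correspondence with no restriction on the degree, the residual characteristic, or the form of $G$, which may be wildly ramified and need not be quasi-split. When $G$ is not quasi-split, $G'$ is either a quotient of $G$ or a quasi-split group of smaller absolute rank, depending on $n$.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field of residual characteristic $p$ whose group $\mu_n$ of $n$-th roots of unity has order $n$. Let $\mathbf G$ be an isotropic, absolutely almost simple, simply-connected group over $F$, and put $G=\mathbf G(F)$. Deligne \cite{De96} and Brylinski-Deligne \cite{BD01} attach to these data a central extension
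\begin{equation}
1\rightarrow\mu_n\rightarrow\wt G\rightarrow G\rightarrow 1.
\end{equation}
When $\mu_n$ contains every root of unity in $F$, this is the universal topological central extension of $G$ \cite{Pr04}. A representation is \emph{genuine} if $\mu_n$ acts by a fixed faithful character $\varepsilon$.

Suppose for the moment that $\mathbf G$ is split. In the tame case $p\nmid n$, Savin \cite{S88,S04} matched the genuine Iwahori-Hecke algebra of $\wt G$ with the Iwahori-Hecke algebra of a linear group $G'$; see also \cite{Mc12,GG18}. If $\mathbf G$ is simply-laced, then $\mathbf G'=\mathbf G/Z_n$, with $Z_n$ the $n$-torsion of the center. The resulting equivalence of Bernstein components is called a local Shimura correspondence.

In the wild case $p\mid n$, the known correspondences concern double covers. Loke-Savin \cite{LS10} treated $\SL_2(\mathbb Q_2)$, and Wood \cite{W14} and Takeda-Wood \cite{TW18} treated symplectic groups. Karasiewicz \cite{K20} obtained the correspondence for simply-laced Chevalley groups over $\mathbb Q_2$. Karasiewicz-Takeda \cite{KT25} constructed a type for these groups over every $2$-adic field, and identified its Hecke algebra in types $A_r$, $D_{2r+1}$, $E_6$ and $E_7$. Building on their study of split tori \cite{KT26}, they also predicted the analogous statements for split groups and general $n$.

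In this paper we prove the correspondence for every $\mathbf G$, $F$ and $n$. Most of the work concerns groups that are not split, where two new difficulties appear. A minimal Levi subgroup $M$ need not be abelian, so the theory of Heisenberg groups no longer supplies a representation from which to start. Also, the rank one subgroups are no longer copies of $\SL_2$, so the Steinberg relations do not compute the quadratic relations.

Let $M_0$ be the maximal compact subgroup of $M$ and let $I\supset M_0$ be an Iwahori subgroup. A tilde denotes the inverse image in $\wt G$. A construction of Dat \cite{Da09} and Crisp-Meir-Onn \cite{CMO19} takes an irreducible genuine representation $\sigma$ of $\wt M_0$ to an irreducible representation $\rho$ of $\wt I$. We study the algebra
\[
\mathcal H=\{f\in C_c^\infty(\wt G,\mathrm{End}(\rho))\mid f(k_1gk_2)=\rho(k_1)f(g)\rho(k_2)\text{ for }k_1,k_2\in\wt I\}.
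\]

\begin{theorem}(See Theorems \ref{IM} and \ref{type}.)
For every $\sigma$, the smooth $\wt G$-representations generated by their $\rho$-isotypic vectors form a single Bernstein component. The algebra $\mathcal H$ has an Iwahori-Matsumoto presentation, up to a $2$-cocycle on the elements of length zero.
\end{theorem}

The main result concerns particular representations $\sigma$, which we call \emph{pseudo-spherical}. For these the finite part of $\mathcal H$ has the same parameters as the finite part of the Iwahori-Hecke algebra of $G$. Table \ref{tab} lists the groups that are not quasi-split, together with the ramified odd unitary groups, and attaches an integer $b$ to each. For unramified $\mathbf G$, the group $\mathbf G_{Q,n}$ is defined by the usual modified root datum (Subsection \ref{cover}); it is $\mathbf G/Z_n$ in the simply-laced case.

\begin{theorem}(See Theorem \ref{main}.)\label{mainintro}
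There are a pseudo-spherical $\sigma$ and a connected semisimple $F$-group $\mathbf G'$ such that $\mathcal H$ is isomorphic to the Iwahori-Hecke algebra of $G'$. Hence the Bernstein component of $\rho$ is equivalent to the Iwahori component of $G'$. One can take $\mathbf G'$ as follows.
\begin{enumerate}
\item If $\mathbf G$ is unramified, then $\mathbf G'=\mathbf G_{Q,n}$.
\item If $\mathbf G$ is quasi-split and ramified, but is not an odd unitary group, then $\mathbf G'$ is isogenous to $\mathbf G$.
\item If $\mathbf G$ is in Table \ref{tab} and $\gcd(n,b)=1$, then $\mathbf G'=\mathbf G/Z_n$.
\item If $\mathbf G$ is in Table \ref{tab} and $\gcd(n,b)>1$, then $\mathbf G'$ is isogenous to the group in the last column.
\end{enumerate}
In cases (2) and (4), the lattice $\Lambda_n$ of Section \ref{shimura} specifies $\mathbf G'$ within its isogeny class.
\end{theorem}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.25}
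\begin{tabular}{|l|c|c|c|}\hline
$G$, of $F$-rank $r$ & $b$ & $G^\flat_{\der}$ & $G'$ in case (4)\\ \hline
$\SU^{\ram}_{2r+1}$ & $2$ & $\SU^{\ram}_{2r+1}$ & $\Spin_{2r+1}$\\
$\SL_{r+1}(D)$, $D$ a division algebra of degree $d>1$ & $d$ & $\SL_{r+1}(F_d)$ & $\SL_{r+1}(F_d)$\\
inner form of $\SU^{\ur}_{2r+2}$ & $2$ & $\SU^{\ur}_{2r+1}$ & $\SU^{\ur}_{2r+1}$\\
inner form of $\SU^{\ram}_{2r+2}$ & $2$ & $\SU^{\ram}_{2r}$ & $\SU^{\ram}_{2r}$\\
$\Spin(V)$, $\dim V=2r+3\geq7$ & $2$ & $\Spin_{2r+1}$ & $\Sp_{2r}$\\
$\Spin(V)$, $\dim V=2r+4\geq 8$ & $2$ & $\Spin^{\ur}_{2r+2}$ & $\Spin^{\ur}_{2r+2}$\\
quaternionic, of type $C_l$ ($l\geq2$) or $D_l$ ($l\geq4$) & $2$ & $\SU^{\ur}_{s}$ & $\SU^{\ur}_{s}$\\
inner form of $E_6$, $r=2$ & $3$ & ${}^3D_4^{\ur}$ & ${}^3D_4^{\ur}$\\
inner form of $E_7$, $r=4$ & $2$ & ${}^2E_6^{\ur}$ & ${}^2E_6^{\ur}$\\ \hline
\end{tabular}
\medskip
\caption{The superscripts mark unramified and ramified quasi-split outer forms, and $F_d/F$ is unramified of degree $d$. The subgroup $G^\flat$ is defined in Subsection \ref{flat}. The integer $s\in\{2r,2r+1\}$ is $l-1$ if $\mathbf G$ does not split over an unramified extension, $l-2$ if Frobenius has order $4$ on the local Dynkin diagram, and $l$ otherwise.}\label{tab}
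\end{table}

Case (4) shows that the formula $\mathbf G'=\mathbf G/Z_2$ of \cite{K20} does not carry over to inner forms. For example, let $q$ be the order of the residue field. The Iwahori-Hecke algebra of the inner form of $E_7$ has parameters $q,q,q^2,q^2,q^2$. On its double cover, every pseudo-spherical $\sigma$ gives $q,q,q,q^2,q^2$.

Several ideas come from earlier work. The use of $\rho$ as a type for wild covers is due to Karasiewicz-Takeda \cite{KT25}. Section \ref{hecke} follows the pattern of Howlett-Lehrer \cite{HL80}, Morris \cite{Mo93} and Adler-Fintzen-Mishra-Ohara \cite{AFMO}; for $\SL_2$ compare Crisp \cite{Cr}. The Glauberman correspondence was used to construct types for classical groups by Stevens \cite{St01}. Lemma \ref{normalize} serves the same purpose as the quadratic twist of Fintzen-Kaletha-Spice \cite{FKS23}.

The paper is organized as follows. Section \ref{notation} fixes notation and Section \ref{factorizations} constructs $\rho$. Section \ref{hecke} gives the presentation of $\mathcal H$, and Section \ref{component} shows that $\rho$ is a type.

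Sections \ref{parameters} and \ref{pseudo} are the core of the paper. Section \ref{parameters} separates the computation of each parameter into a wild condition and a tame condition (Proposition \ref{param}). The wild condition is the non-vanishing of one explicit measure (Lemma \ref{gamma}). Section \ref{pseudo} constructs pseudo-spherical representations by applying the Glauberman correspondence in two directions: up from a quasi-split subgroup of $G$, and down from the points of $\mathbf G$ over a splitting field. Section \ref{shimura} identifies $\mathbf G'$.

\section{Notation}\label{notation}

\subsection{The Group and Its Apartment}

Boldface letters denote algebraic groups and ordinary letters their $F$-points. We use Bruhat-Tits theory and the tables of local Dynkin diagrams freely \cite{Ti79,KP23}. The residue field of $F$ is $\mathbb F_q$. For a finite extension $E/F$, let $\mathfrak p_E=(\varpi_E)$ be the maximal ideal, and put $\varpi=\varpi_F$.

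Let $\mathbf S$ be a maximal split torus, of dimension $r$, with centralizer $\mathbf M$, normalizer $\mathbf N$, Weyl group $W$ and apartment $\mathcal A$. Choose an $F$-torus $\mathbf S^{\ur}\supset\mathbf S$ which is a maximal split torus over the maximal unramified extension $F^{\ur}$. Its centralizer $\mathbf T$ is a maximal torus, and any two choices are conjugate under $M_0$. Let $A$ be the prime-to-$p$ torsion subgroup of $S^{\ur}$, and let $A_{\ad}$ be its analog in the adjoint group. Then $M_0=A\ltimes M_+$ with $M_+$ a pro-$p$ group. Put $T_+=T\cap M_+$ and $T_0=A\times T_+$. The group $W_{\mathrm{aff}}=N/M_0$ is generated by the reflections in the walls of $\mathcal A$, and its translation subgroup is $\Lambda=M/M_0$.

For $x\in\mathcal A$, let $K_x$ be the parahoric subgroup and $K_x^+$ its pro-unipotent radical. For an alcove $C$, let $I_C$ be the Iwahori subgroup.

A wall $H$ determines a Levi subgroup $L_H\supset M$ of semisimple $F$-rank one. The groups $K_H=L_H\cap K_x$ and $K_H^+=L_H\cap K_x^+$ do not depend on $x\in H$. Their intersections with the two root groups of $L_H$ are denoted by $U_H,U_H^-$ and $U_{H+},U_{H+}^-$. Let $\mathsf U_H=U_H/U_{H+}$, let $\mathsf Z_H$ be its center, and put $q_H=|\mathsf U_H|$. The finite reductive group $\mathsf G_H=K_H/K_H^+$ has maximal torus $A$. The simply-connected cover of its derived group is $\SL_2(q_H)$ or $\SU_3(q)$, and we say that $H$ has type $\SL_2$ or $\SU_3$ accordingly. In type $\SU_3$ the two simple roots are part of a basis of the characters of $\mathbf S^{\ur}_{\ad}$, so $A_{\ad}$ maps onto the maximal torus of $\mathrm{PU}_3(q)$. In type $\SL_2$ the torus acts on $\mathsf U_H$ by a group containing all squares. It follows that
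\begin{equation}\label{tri}
\text{the only $A_{\ad}$-stable subgroups of $\mathsf U_H$ are $1$, $\mathsf Z_H$ and $\mathsf U_H$.}
\end{equation}

The Iwahori-Hecke algebra of $G$ is the Hecke algebra of $W_{\mathrm{aff}}$ with parameters $q_H$. For an isogenous group one takes the crossed product with the stabilizer of an alcove in the Iwahori-Weyl group \cite{IM65,Vi16}.

\subsection{A Quasi-Split Subgroup}\label{flat}

If $\mathbf G$ is quasi-split, put $\mathbf G^\flat=\mathbf G$ and fix a special vertex $o$. We take $o$ to be hyperspecial if $\mathbf G$ is unramified, and to have reductive quotient $\Sp_{2r}$ if $\mathbf G=\SU^{\ram}_{2r+1}$.

Suppose that $\mathbf G$ is not quasi-split. By the tables in \cite{Ti79}, its local Dynkin diagram over $F^{\ur}$ has a Frobenius orbit $O$ of special nodes whose removal leaves the diagram, over $F^{\ur}$, of the group in the third column of Table \ref{tab}. Let $o\in\mathcal A$ be the barycenter of the corresponding vertices. Let $\mathbf S_O\subset\mathbf S^{\ur}_{\ad}$ be the common kernel of the gradients of the nodes outside $O$, and let $\mathbf G^\flat$ be its centralizer in $\mathbf G$.

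Over $F^{\ur}$ this is a Levi subgroup, so $\mathbf G^\flat_{\der}$ is simply-connected. None of its roots vanishes on $\mathbf S$, so $\mathbf G^\flat\cap\mathbf M=\mathbf T$ and $\mathbf G^\flat$ is quasi-split. The table shows that its relative Weyl group is $W$, so $o$ is special. The groups $G$ and $G^\flat$ have the same reductive quotient at $o$, and the derived group of this quotient is simply-connected.

\begin{lemma}
The group $\mathbf G^\flat$ is the centralizer of an element $z\in A_{\ad}$.
\end{lemma}

\textbf{Proof:} In the quasi-split case take $z=1$. Otherwise let $d=|O|$. Omitting one node of $O$ leaves a basis of the roots of $\mathbf S^{\ur}$. Hence $\mathbf S_O$ is a torus whose character lattice is generated by the $d$ nodes of $O$, subject to the relation that their sum is zero. Its prime-to-$p$ torsion is therefore cyclic of order $1+q+\dots+q^{d-1}$. Let $z$ be a generator.

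On $\langle z\rangle$ the nodes of $O$ give the powers $1,q,\dots,q^{d-1}$ of a faithful character. A positive root gives the power $\sum_{i=1}^{d-1}c_iq^i$, where the $c_i$ are its coefficients. If $\mathbf G$ splits over $F^{\ur}$, then $c_i\leq1$. If not, then $d=2$ and $c_1\leq2$. In both cases the root kills $z$ only if every $c_i$ is zero. The centralizer of $z$ is connected because $\mathbf G$ is simply-connected.\EndProof

Let $H$ be a wall through $o$. The derived group of $L_H\cap G^\flat$ is either $\SL_2$ over a finite extension of $F$ or $\SU_3$ over $F$. It is an unramified $\SU_3$ exactly when $H$ has type $\SU_3$. If it is a ramified $\SU_3$ we call $H$ \emph{exceptional}; this happens only for $G=\SU^{\ram}_{2r+1}$.

In every case the centers of the two root groups of $L_H\cap G^\flat$ generate a subgroup $\SL_2(E_H)$. Let $\alpha_H$ be the root of $\mathbf T$, defined over $E_H$, that belongs to its upper root group. Parametrize this root group by $y\mapsto x_H(y)$ so that units correspond to the wall $H$. The elements $y$ of valuation $k$ then correspond to a parallel wall $H_k$. By (\ref{tri}), the image of $x_H(\mathfrak p_{E_H}^k)$ in $\mathsf U_{H_k}$ is $\mathsf Z_{H_k}$. If $\mathbf G$ is not in Table \ref{tab}, then every wall parallel to $H$ is one of the $H_k$.

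\begin{lemma}\label{denominators}
Let $\mathbf G$ be in Table \ref{tab} and let $E$ be the splitting field of $\mathbf T$. Embed $\mathcal A$ in the apartment $\mathcal A_E$ of $\mathbf T$ over $E$. Choose a special point $v_0\in\mathcal A_E$, and normalize so that the walls of $\mathcal A_E$ are given by $\alpha(x-v_0)\in\Z$.
\begin{enumerate}
\item The degree $[E:F]$ divides a power of $b$.
\item If $x$ lies on a wall $H$ of $\mathcal A$ and $\alpha$ is a root of $\mathbf T$ in $\mathbf L_H$, then $\alpha(x-v_0)\in\Z[1/b]$. For $x=o$ this holds for all roots.
\item For $H\ni o$, the index of the progression $(H_k)$ among all walls parallel to $H$ divides a power of $b$.
\end{enumerate}
\end{lemma}

\textbf{Proof:} Frobenius acts on $\mathbf S^{\ur}$ through the local Dynkin diagram, with order dividing a power of $b$. Inertia acts on $\mathbf T$ with order at most $2$, and acts trivially unless $b=2$. This gives (1).

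The walls over $F^{\ur}$ have equations with coefficients in $\Z$ if inertia acts trivially, and in $\Z[1/2]$ otherwise. The point $o$ is the average of a Frobenius orbit of special vertices over $F^{\ur}$, so (2) holds for $o$. The wall $H$ is cut out by an affine root over $F^{\ur}$. On $\mathcal A$, the root $\alpha$ is $0$, $\pm1$, $\pm2$ or $\pm\frac12$ times the gradient of this affine root, and the last two possibilities occur only when $b=2$. This gives (2), and (3) follows from (1) and (2).\EndProof

\subsection{The Cover}\label{cover}

Let $Y$ be the cocharacter lattice of $\mathbf T$. Let $Q$ be the Weyl-invariant quadratic form on $Y$ with value $1$ on short coroots, and let $B(\lambda,\lambda')=Q(\lambda+\lambda')-Q(\lambda)-Q(\lambda')$. Put
\[
Y_{Q,n}=\{\lambda\in Y\mid B(\lambda,Y)\subset n\Z\},\qquad n_\alpha=n/\gcd(n,Q(\alpha^\vee)).
\]
If $\mathbf G$ is unramified, $\mathbf G_{Q,n}$ is the unramified group with cocharacter lattice $Y_{Q,n}$, coroots $n_\alpha\alpha^\vee$, and the same Frobenius action. For $H\ni o$ we write $Q_H=Q(\alpha_H^\vee)$ and $n_H=n_{\alpha_H}$.

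Let $(\cdot,\cdot)_E$ be the $n$-th Hilbert symbol of $E$. There is a unit $\xi_E$ that pairs trivially with all units and for which $(\xi_E,\varpi_E)_E$ has order $n$.

Write $n=n_pn'$, where $n_p$ is a power of $p$ and $p\nmid n'$. Then $\wt G$ is the fiber product of its wild part $G^{\w}=\wt G/\mu_{n'}$ and its tame part $G^{\tm}=\wt G/\mu_{n_p}$. The inverse images of a subgroup $J\subset G$ are written $J^{\w}$ and $J^{\tm}$. In computations with $G^{\w}$ we replace $\xi_E$ by its component in $1+\mathfrak p_E$. If $n_p>1$, then $F$ has characteristic zero.

The cover $\wt G$ comes from the extension of $\mathbf G$ by $\mathbf K_2$ attached to $Q$. We use the following known properties.

\begin{enumerate}
\item[(C1)] Unipotent radicals of parabolic subgroups lift canonically to $\wt G$, and we identify them with their lifts. The adjoint group acts on $\wt G$, extending conjugation and respecting these lifts \cite{BD01}.
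\item[(C2)] For $u\neq1$ in a root group, define $m(u)\in\wt N$ by $u=v_1m(u)v_2$ with $v_1,v_2$ in the opposite root group. For $H\ni o$ put $w(y)=m(x_H(y))$ and $h(y)=w(y)w(1)^{-1}$. Then $h(y)h(y')=(y,y')_{E_H}^{Q_H}h(yy')$. See \cite[3.9]{De96} and \cite[\S2]{Li}.
\item[(C3)] Let $\mathbf T'$ be a maximal $F$-torus and let $\lambda$ be a cocharacter of $\mathbf T'$ defined over a finite separable extension $E$. For $y\in E^\times$ and $t\in T'$, the commutator of lifts of $N_{E/F}\lambda(y)$ and $t$ is $(y,t^{B(\lambda,\cdot)})_E$. This is the projection formula applied to the description of the commutator as a cup product \cite[\S3]{De96}, \cite{We09}.
\item[(C4)] The tame cover of a parahoric subgroup is obtained from an algebraic central extension of its reductive quotient by $\mathbf G_m$, by taking $\mathbb F_q$-points, pushing out and inflating. See \cite[\S12]{BD01} and \cite{GW}.
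\item[(C5)] If $E/F$ is Galois, then $\mathrm{Gal}(E/F)$ acts on the $n$-fold cover of $\mathbf G(E)$, fixing $\mu_n$ and respecting the canonical lifts. The restriction of this cover to $G$ is the push-out of $\wt G$ by $\zeta\mapsto\zeta^{[E:F]}$. This is functoriality of the $\mathbf K_2$-extension.
\end{enumerate}

By (C4), $A^{\tm}$ is abelian. Moreover, the map from $\SL_2(q_H)$ or $\SU_3(q)$ to $\mathsf G_H$ lifts uniquely to the tame cover. Let $A_H\subset A^{\tm}$ be the image of its diagonal torus. Let $A_H'\subset A_H$ be the image of the diagonal torus of the $\SL_2$ generated by $\mathsf Z_H$ and its opposite. Thus $A_H'=A_H$ in type $\SL_2$.

\section{Iwahori Factorizations}\label{factorizations}

For a compact group $J$, let $e_J$ be its Haar probability measure. For an irreducible smooth representation $\sigma$, let $e_\sigma$ be the central idempotent. An \emph{Iwahori factorization} of a profinite group $J$ is a triple $(U^-,L,U)$ of closed subgroups such that $L$ normalizes $U^-$ and $U$, and multiplication $U^-\times L\times U\rightarrow J$ is bijective. The next lemma is known \cite{Da09,CMO19}; we include the short proof.

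\begin{lemma}\label{induction}
Let $\sigma$ be an irreducible representation of $L$. There is a unique irreducible representation $\rho=i(\sigma)$ of $J$ such that $\sigma$ occurs in both $\rho^U$ and $\rho^{U^-}$. Moreover:
\begin{enumerate}
\item $\rho^U\cong\sigma\cong\rho^{U^-}$, and the $U$-translates of $\rho^{U^-}$ span $\rho$;
\item $e_Ue_{U^-}$ acts on $\rho^U$ by the scalar $\dim\sigma/\dim\rho$;
\item $e_Ue_{U^-}e_\sigma$ acts by zero on every other irreducible representation of $J$.
\end{enumerate}
\end{lemma}

\textbf{Proof:} The $U^-$-invariants of $\Ind_{LU}^J\sigma$ are isomorphic to $\sigma$, and the same holds with $U$ and $U^-$ exchanged. By Frobenius reciprocity, $\Ind_{LU}^J\sigma$ and $\Ind_{LU^-}^J\sigma$ have exactly one common irreducible constituent $\rho$. This proves the first assertion and (3), and also (1), since $J=ULU^-$. For unit vectors $v\in\rho^U$ and $v'\in\rho^{U^-}$, Schur orthogonality gives
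\[
\frac1{\dim\rho}=\int_J|\langle jv,v'\rangle|^2dj=\int_L|\langle lv,e_Uv'\rangle|^2dl=\frac{\|e_Uv'\|^2}{\dim\sigma}.
\]
This proves (2).\EndProof

Now let $J$ be one of the groups $I_C$, $I_C\cap I_{C'}$, $K_x^+$, or the intersection of one of these with a Levi subgroup containing $M$. Each parabolic subgroup containing $M$ gives an Iwahori factorization of $J$. By (C1) it also gives one of $\wt J$ and of $J^{\w}$.

\begin{lemma}\label{independence}
Let $\sigma$ be an irreducible representation of the inverse image of $J\cap M$. The representation $i_J(\sigma)=i(\sigma)$ does not depend on the minimal parabolic subgroup used to define it. For a parabolic subgroup with Levi factor $L\supset M$, we have $i_J(\sigma)=i(i_{J\cap L}(\sigma))$.
\end{lemma}

\textbf{Proof:} Fix a minimal parabolic subgroup $MU$ inside the given parabolic subgroup, and use its intersection with $L$ to define $i_{J\cap L}$. Taking invariants in two stages shows that the invariants of $i(i_{J\cap L}(\sigma))$ under $J\cap U$ and under $J\cap U^-$ are both $\sigma$. This proves the formula for this choice of $MU$.

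If $L$ has semisimple rank one, its two minimal parabolic subgroups containing $M$ are opposite, so they define the same $i_{J\cap L}(\sigma)$. Thus adjacent minimal parabolic subgroups define the same $i_J(\sigma)$, and hence all of them do.\EndProof

We recall the Glauberman correspondence \cite[Chapter 13]{Is76}. Let $\Gamma$ be a finite solvable group of order prime to $p$, acting on a pro-$p$ group $J$. There is a canonical bijection $\rho\mapsto\rho^*$ from the $\Gamma$-invariant irreducible representations of $J$ to the irreducible representations of $J^\Gamma$. It commutes with automorphisms normalizing $\Gamma$ and with twisting by invariant characters, and it can be computed in stages along a normal series of $\Gamma$. If $\Gamma$ has prime order $\ell$, then $\rho^*$ occurs in $\rho|_{J^\Gamma}$ with multiplicity $\pm1$ modulo $\ell$, and all other multiplicities are divisible by $\ell$. In our applications $J$ is a wild cover. Then $J^\Gamma$ is the full inverse image of the fixed subgroup, by coprimality, and the correspondence preserves genuineness.

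\begin{lemma}\label{glauberman}
If $\Gamma$ preserves each term of an Iwahori factorization $(U^-,L,U)$ of $J$ and fixes the irreducible $L$-representation $\tau$, then $i(\tau)^*=i(\tau^*)$.
\end{lemma}

\textbf{Proof:} We may assume that $\Gamma$ has prime order $\ell$, and work in a sufficiently large finite quotient of $J$. Put $\rho=i(\tau)$ and $a=e_Ue_{U^-}e_\tau$, so that $e_\rho a=a$. Reduce modulo a prime above $\ell$ and apply the Brauer homomorphism, which restricts $\Gamma$-invariant functions on $J$ to $J^\Gamma$. The order of a $\Gamma$-stable subgroup is congruent to the order of its fixed subgroup. Together with the congruences recalled above, this shows that $e_\rho$ goes to $e_{\rho^*}$ and $a$ goes to $a^*=e_{U^\Gamma}e_{(U^-)^\Gamma}e_{\tau^*}$.

Thus $e_{\rho^*}a^*\equiv a^*$. By Lemma \ref{induction}(2), $a^*$ has a power of $p$ as an eigenvalue, so $a^*\not\equiv0$. Therefore $e_{\rho^*}a^*\neq0$, and Lemma \ref{induction}(3) gives $\rho^*=i(\tau^*)$.\EndProof

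\section{The Hecke Algebra}\label{hecke}

Fix an irreducible genuine representation $\sigma$ of $\wt M_0$. Let $W_\sigma$ be its stabilizer in $W_{\mathrm{aff}}$, and put $\Lambda_\sigma=\Lambda\cap W_\sigma$. For an alcove $C$ put
\[
\rho_C=\rho_C(\sigma)=i_{I_C}(\sigma),\qquad X_C=\text{c-}\Ind_{\wt I_C}^{\wt G}\rho_C.
\]
We regard a $\wt G$-map $X_C\rightarrow X_{C'}$ as a compactly supported equivariant function $\wt G\rightarrow\Hom(\rho_C,\rho_{C'})$. Composition is then convolution, and $\mathcal H=\mathrm{End}_{\wt G}(X_C)$.

Given a minimal parabolic subgroup $MU$, we say that $C'$ is \emph{above} $C$ if $I_C\cap U\subset I_{C'}$ and $I_{C'}\cap U^-\subset I_C$. Any two alcoves are in this position for some $MU$.

\begin{lemma}\label{intertwining}
The space $\Hom_{\wt I_C\cap\wt I_{C'}}(\rho_C(\sigma),\rho_{C'}(\sigma'))$ is one-dimensional if $\sigma\cong\sigma'$, and is zero otherwise.
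\end{lemma}

\textbf{Proof:} Put $J=I_C\cap I_{C'}$ and choose $MU$ so that $C'$ is above $C$. The $(I_C\cap U^-)$-invariants of $\rho_C(\sigma)$ form a copy of $\sigma$, which generates $\rho_C(\sigma)$ under $I_C\cap U\subset J$. A $\wt J$-map sends this copy into the $(I_{C'}\cap U^-)$-invariants of $\rho_{C'}(\sigma')$, which form a copy of $\sigma'$. Hence the space embeds in $\Hom_{\wt M_0}(\sigma,\sigma')$.

Conversely, $e_{J\cap U}e_{J\cap U^-}e_\sigma$ is nonzero on the first copy of $\sigma$. So $\rho_C(\sigma)$ contains $i_J(\sigma)$, and by symmetry so does $\rho_{C'}(\sigma)$.\EndProof

It follows that the double coset $\wt I_{C'}w\wt I_C$ supports a one-dimensional space of maps $X_C\rightarrow X_{C'}$ if $w\in W_\sigma$, and supports no nonzero map otherwise. Let $\Theta_{C',C}$ be a nonzero map supported on $\wt I_{C'}\wt I_C$. For $w\in W_\sigma$, translation gives an isomorphism $\iota_w:X_C\rightarrow X_{wC}$, unique up to a scalar. The elements $f_w=\Theta_{C,wC}\,\iota_w$, for $w\in W_\sigma$, form a basis of $\mathcal H$. We write $\sim$ for equality up to a nonzero scalar.

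Let $C,C'$ be adjacent alcoves, separated by a wall $H$ with reflection $s$. Let $K$ be the parahoric subgroup of their common face. By Lemma \ref{intertwining}, $\Ind_{\wt I_C}^{\wt K}\rho_C$ is irreducible if $s\notin W_\sigma$, and is a sum of two inequivalent irreducible representations if $s\in W_\sigma$. In the first case put $q_H(\sigma)=1$. In the second case let $q_H(\sigma)\geq1$ be the ratio of the two dimensions.

\begin{proposition}\label{rankone}
The map $\Theta_{C',C}$ is invertible, and $q_H(\sigma)$ depends only on $H$ and $\sigma$. If $s\in W_\sigma$, then $f_s$ can be scaled so that $(f_s-q_H(\sigma))(f_s+1)=0$. If $q_H(\sigma)=1$, then $\Theta_{C,C'}\Theta_{C',C}\sim1$.
\end{proposition}

\textbf{Proof:} The maps in question are induced from $\wt K$. If $s\notin W_\sigma$, everything follows from Schur's lemma. Suppose that $s\in W_\sigma$. The support of $f_s$ does not meet $\wt I_C$, so $f_s$ has trace zero on $\Ind_{\wt I_C}^{\wt K}\rho_C$. Its two eigenvalues are therefore nonzero and in the ratio $-q_H(\sigma)$. Since $f_s^2\sim\Theta_{C,C'}\Theta_{C',C}$, it only remains to prove independence of the face in $H$.

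Let $\rho_H=i_{I_C\cap L_H}(\sigma)$. By the proof of Lemma \ref{intertwining}, its induction to $\wt K_H$ has two constituents $\pi_1,\pi_2$. The groups $K$ and $I_C$ have Iwahori factorizations with middle terms $K_H$ and $I_C\cap L_H$, and with the same outer terms. By Lemmas \ref{induction} and \ref{independence}, each $i(\pi_j)$ contains $\rho_C$. So these are the two constituents of $\Ind_{\wt I_C}^{\wt K}\rho_C$. Computing the scalar of Lemma \ref{induction}(2) in two ways gives
\[
\dim\pi_j/\dim i(\pi_j)=\dim\rho_H/\dim\rho_C.
\]
Thus $q_H(\sigma)$ is the ratio of the dimensions of $\pi_1$ and $\pi_2$.\EndProof

We call $H$ a \emph{$\sigma$-wall} if $q_H(\sigma)>1$. The set of $\sigma$-walls is $W_\sigma$-stable, and the reflections in them generate a normal subgroup $W_\sigma^\circ$ of $W_\sigma$. This is a Coxeter group, whose simple reflections correspond to the walls of the chamber containing $C$. If $\Omega\subset W_\sigma$ is the stabilizer of that chamber, then $W_\sigma=W_\sigma^\circ\rtimes\Omega$.

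\begin{theorem}\label{IM}
The algebra $\mathcal H$ is the crossed product of the Hecke algebra of $W_\sigma^\circ$, with parameters $q_H(\sigma)$, and a twisted group algebra of $\Omega$.
\end{theorem}

\textbf{Proof:} We first claim that
\begin{equation}\label{compose}
\Theta_{C'',C'}\Theta_{C',C}\sim\Theta_{C'',C}\quad\text{if no $\sigma$-wall separates $C'$ from both $C$ and $C''$.}
\end{equation}
If no wall at all does so, then $I_{C''}I_{C'}I_C=I_{C''}I_C$. By Proposition \ref{rankone}, each $\Theta$ is therefore a product of invertible maps along a minimal gallery, and (\ref{compose}) holds in this case. In general, follow a minimal gallery from $C'$ to $C''$. A step that moves away from $C$ is covered by the case just treated. A step that moves toward $C$ crosses a wall separating $C'$ from both $C$ and $C''$. That wall has parameter $1$, so the two crossings cancel by Proposition \ref{rankone}. This proves the claim.

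Let $\ell(w)$ be the number of $\sigma$-walls between $C$ and $wC$. By (\ref{compose}), $f_vf_w\sim f_{vw}$ whenever $\ell(vw)=\ell(v)+\ell(w)$.

Let $s$ be a simple reflection of $W_\sigma^\circ$, with wall $H$. Choose an alcove $C'$ in the chamber of $C$ with a face in $H$. By (\ref{compose}), $\Theta_{C',C}$ conjugates $f_s$ to a multiple of the corresponding element for $C'$. So we can scale $f_s$ to have eigenvalues $q_H(\sigma)$ and $-1$. Since all parameters exceed $1$, a normalized $f_s$ can be conjugate to $c$ times a normalized $f_{s'}$ only if $c=1$.

For $\omega\in\Omega$ this gives $f_\omega f_sf_\omega^{-1}=f_{\omega s\omega^{-1}}$. A braid relation holds up to a scalar $c$, and has the form $f_sf=cff_{s'}$ with $f$ invertible. So it holds exactly. We obtain a homomorphism from the crossed product to $\mathcal H$, and it takes a basis to a basis.\EndProof

\section{Representations Generated By $\rho$-isotypic Vectors}\label{component}

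Fix a minimal parabolic subgroup $MU$ and a smooth $\wt G$-representation $\mathscr V$. An element $\varphi$ of $\Hom_{\wt G}(X_C,\mathscr V)=\Hom_{\wt I_C}(\rho_C,\mathscr V)$ induces an $\wt M_0$-map
\[
\overline\varphi:\sigma\cong(\rho_C)_{I_C\cap U}\rightarrow\mathscr V_U
\]
to the Jacquet module.

\begin{lemma}\label{jacquet}
The map $\varphi\mapsto\overline\varphi$ is injective. If $C'$ is above $C$, then $\overline{\varphi\,\Theta_{C,C'}}=c\,\overline\varphi$ for a constant $c$ independent of $\varphi$.
\end{lemma}

\textbf{Proof:} If $C'$ is above $C$, the restriction of $\varphi\,\Theta_{C,C'}$ to $\rho_{C'}$ has the form
\[
v\mapsto\sum_{u\in(I_{C'}\cap U)/(I_C\cap U)}u\,\varphi(a(u^{-1}v)),
\]
where $a:\rho_{C'}\rightarrow\rho_C$ is as in Lemma \ref{intertwining}. The map $v\mapsto\sum_ua(u^{-1}v)$ induces an $\wt M_0$-map $\sigma\rightarrow\sigma$ on coinvariants. This is the scalar $c$.

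Suppose that $\overline\varphi=0$. If $C'$ is sufficiently far above $C$, then $e_{I_{C'}\cap U}$ kills $\varphi(\rho_C)$. By the formula it also kills the image of $\rho_{C'}$. Since $\rho_{C'}$ is irreducible and has nonzero $(I_{C'}\cap U)$-invariants, $\varphi\,\Theta_{C,C'}=0$. Hence $\varphi=0$.\EndProof

The irreducible representations of $\wt M$ are finite-dimensional, and $\wt M/\wt M_0$ is abelian. So those containing $\sigma$ form one orbit under unramified twists. This orbit defines a Bernstein component $\mathcal R(\wt G,\sigma)$ of the category of smooth representations \cite{BD84}.

\begin{theorem}\label{type}
The category $\mathcal R(\wt G,\sigma)$ consists of the representations generated by their $\rho_C$-isotypic vectors. It is equivalent to the category of right $\mathcal H$-modules.
\end{theorem}

\textbf{Proof:} Let $\mathscr V$ be irreducible. It lies in $\mathcal R(\wt G,\sigma)$ if and only if $\mathscr V_U$ contains $\sigma$ for some $MU$. By Lemma \ref{jacquet}, this holds if $\mathscr V$ contains $\rho_C$.

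Conversely, lift a copy of $\sigma$ from $\mathscr V_U$ to $\mathscr V$. The lift is fixed by $I_{C'}\cap U^-$ for a suitable alcove $C'$. Applying $e_{I_{C'}\cap U}$ does not change its image in $\mathscr V_U$. By Lemma \ref{induction}(3), $\mathscr V$ contains $\rho_{C'}$. Since $X_{C'}\cong X_C$, it contains $\rho_C$.

Thus the irreducible quotients of the finitely generated projective representation $X_C$ are exactly the irreducible objects of the component. By the Bernstein decomposition, $X_C$ is a projective generator of the component. Both assertions follow, as in \cite[Theorem 4.3]{BK98}.\EndProof

\begin{corollary}\label{cocycle}
Suppose that $W_\sigma=W_\sigma^\circ\Lambda_\sigma$, that $\Lambda_\sigma$ has rank $r$, and that its elements are represented by central elements of $\wt M$. Then the twisted group algebra in Theorem \ref{IM} is $\C[\Omega]$.
\end{corollary}

\textbf{Proof:} The elements $\lambda\in\Lambda_\sigma$ for which $\lambda C$ is above $C$ generate $\Lambda_\sigma$. For such $\lambda$, Lemma \ref{jacquet} shows that $\overline{\varphi f_\lambda}$ is obtained from $\overline\varphi$ by applying a fixed multiple of a central element of $\wt M$. Taking $\mathscr V=X_C$ and using injectivity, we see that these $f_\lambda$ commute. Sending each $f_s$ to its parameter maps $\mathcal H$ onto the twisted group algebra, which is therefore commutative. A symmetric cocycle with values in $\C^\times$ is a coboundary.\EndProof

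\section{The Parameters}\label{parameters}

Call an irreducible genuine representation $\tau$ of $M_+^{\w}$ \emph{stable} if $A_{\ad}$ fixes its isomorphism class. For a wall $H$, put $\eta_H=i_{K_H^+}(\tau)$ and let $R_H(\tau)\subset\mathsf U_H$ be the stabilizer of its class. By (\ref{tri}), $R_H(\tau)$ is $1$, $\mathsf Z_H$ or $\mathsf U_H$. Our first task is to find a usable test for membership in $R_H(\tau)$.

Let $\Gamma$ be a subgroup of $A_{\ad}$, possibly trivial, and let $\tau^*$ be the Glauberman correspondent of $\tau$. For $u\in U_H^\Gamma\smallsetminus U_{H+}$ define a probability measure on $N^{\w}$ by
\begin{equation}\label{gammadef}
\gamma_u=\int_{uU_{H+}^\Gamma}m(u')\,du'.
\end{equation}

\begin{lemma}\label{gamma}
The image of $u$ lies in $R_H(\tau)$ if and only if $\gamma_ue_{\tau^*}\neq0$. In that case $m(u)$ fixes $\tau$.
\end{lemma}

\textbf{Proof:} By Lemma \ref{glauberman} and equivariance, we may replace every group by its $\Gamma$-fixed subgroup and $\tau$ by $\tau^*$. We drop $\Gamma$ from the notation, and write $\eta=\eta_H$, $e=e_{U_{H+}}$ and $e^-=e_{U_{H+}^-}$.

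The group $M_+$ preserves each coset of $U_{H+}$ in $U_H$, and likewise for $U_H^-$. So $\gamma_u$ commutes with $M_+^{\w}$. Since $\gamma_u$ is supported on $m(u)M_+^{\w}$, the relation $\gamma_ue_\tau=e_\tau\gamma_ue_\tau\neq0$ forces $m(u)$ to fix $\tau$, and hence $\eta$.

Write $u=v_1m(u)v_2$. As $u'$ runs over $uU_{H+}$, the corresponding factors stay in the cosets $v_1U_{H+}^-$ and $v_2U_{H+}^-$, by uniqueness of the Bruhat decomposition in $\mathsf G_H$. Also $m(u')$ exchanges $e$ and $e^-$. Integrating over $u'$ gives
\begin{equation}\label{key}
e^-eu\,e^-e_\tau=v_1(e^-ee_\tau)\gamma_uv_2=v_1\gamma_u(ee^-e_\tau)v_2.
\end{equation}
By uniqueness of the Iwahori factorization, this measure is nonzero exactly when $\gamma_ue_\tau\neq0$.

Suppose that $u$ fixes $\eta$. Then $\eta$ extends to the group generated by $u$ and $(K_H^+)^{\w}$, and $u$ preserves the image of $e$. By Lemma \ref{induction}, the operators $e$ and $e^-$ restrict to bijections between each other's images. Hence the left side of (\ref{key}) is nonzero.

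Conversely, suppose that (\ref{key}) is nonzero. By Lemma \ref{induction}(3), its first expression is fixed by left multiplication by $e_\eta$, and its second by $v_1e_\eta v_1^{-1}$. Distinct primitive central idempotents are orthogonal, so $v_1$ fixes $\eta$. Multiplying on the right and using $eu=ue$ shows that $v_2$ fixes $\eta$. Therefore so does $u=v_1m(u)v_2$.\EndProof

In particular, the stabilizer $R_H^-(\tau)$ of $\eta_H$ in the opposite root group is conjugate to $R_H(\tau)$ by the reflection.

Since $p\nmid|A|$, the representation $\tau$ extends to $M_0^{\w}$, and its extensions are permuted simply transitively by the characters of $A$. The next lemma selects one extension that is suited to all walls at once.

\begin{lemma}\label{normalize}
There is a unique extension $\sigma_\tau$ of $\tau$ to $M_0^{\w}$ such that $\det\rho_C(\sigma_\tau)$ has $p$-power order for every alcove $C$.
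\end{lemma}

\textbf{Proof:} Let $\sigma$ be any extension. By Lemma \ref{induction}, $\rho_C(\sigma)$ remains irreducible on the pro-$p$ Sylow subgroup of $I_C^{\w}$, so its dimension is a power of $p$. Twisting $\sigma$ by a character of $A$ twists $\rho_C(\sigma)$ by the same character. So for a given $C$ exactly one extension has the required property. We must compare adjacent alcoves $C$ and $C'$.

Let $H$ be the wall between them, with $U_H\subset I_C$, and let $x$ lie in their common open face. Put $R=R_H(\tau)$ and $\eta=i_{K_x^+}(\tau)$. By Lemma \ref{independence}, $R$ is also the stabilizer of $\eta$ in $\mathsf U_H$. Choose $MU$ with $U_H^-\subset U$, so that $I_C\cap U=K_x^+\cap U$. The invariants of $\rho_C(\sigma)$ under this group form a single copy of $\tau$. By Lemma \ref{induction}, $\eta$ therefore occurs exactly once in $\rho_C(\sigma)$.

By Clifford theory, $\rho_C(\sigma)$ is induced from an extension $\beta$ of $\eta$ to the inverse image of $AR\subset K_x/K_x^+$. The restriction of $\beta$ to $(I_C\cap I_{C'})^{\w}$ is $i_{I_C\cap I_{C'}}(\sigma)$, which is symmetric in $C$ and $C'$. On $A$, the formula for the determinant of an induced representation reads
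\begin{equation}\label{det}
\det\rho_C(\sigma)=\mathrm{sgn}^{\dim\eta}\cdot(\det\beta)^{[\mathsf U_H:R]},
\end{equation}
where $\mathrm{sgn}$ is the sign of the permutation action on $\mathsf U_H/R$. The same formula holds for $C'$ with the opposite root group. The two signs agree, because the Chevalley involution of $\mathsf G_H$ inverts $A$ and exchanges the root groups.\EndProof

Let $\theta$ be a genuine character of $A^{\tm}$. We inflate it to $M_0^{\tm}$ and to $I_C^{\tm}$. Then
\[
\sigma=\sigma_\tau\otimes\theta
\]
is an irreducible genuine representation of $\wt M_0$, and $\rho_C(\sigma)=\rho_C(\sigma_\tau)\otimes\theta$. By the uniqueness in Lemma \ref{normalize}, an element of $N$ fixes $\sigma$ if and only if it fixes both $\tau$ and $\theta$. We say that a wall $H$ is \emph{full} for $\sigma$ if $q_H(\sigma)=q_H$.

\begin{proposition}\label{param}
Let $\sigma=\sigma_\tau\otimes\theta$ and let $H$ be a wall.
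\begin{enumerate}
\item $H$ is a $\sigma$-wall if and only if $R_H(\tau)\neq1$ and $\theta$ is trivial on $A_H'$.
\item $H$ is full if and only if $R_H(\tau)=\mathsf U_H$ and $\theta$ is trivial on $A_H$.
\item A $\sigma$-wall that is not full has type $\SU_3$, and $q_H(\sigma)=q$.
\end{enumerate}
\end{proposition}

\textbf{Proof:} We use the known decomposition of the principal series of a finite reductive group of rank one \cite{HK80}. Let $\chi$ be a character of the torus fixed by the reflection. In type $\SL_2(q')$, the ratio of the dimensions of the two constituents is $q'$ if $\chi$ is trivial on the torus of $\SL_2(q')$, and is $1$ otherwise. In type $\SU_3(q)$, the character $\chi$ is automatically trivial on the torus of $\SL_2(q)$. The ratio is $q^3$ if it is trivial on the torus of $\SU_3(q)$, and is $q$ otherwise. By (C4) this applies to tame covers.

Keep the notation of the previous proof, for the extension $\sigma_\tau$. The conditions in (1) imply that the reflection $s$ in $H$ fixes $\tau$ and $\theta$. So we may assume that $s\in W_\sigma$. The subgroup $\mathsf S=AR\cup RsAR$ of $\mathsf G_H$ then fixes $\eta$. By Mackey's formula, the representation obtained by inducing $\beta\otimes\theta$ to the inverse image of $\mathsf S$ has two constituents. Their inductions to $\wt K_x$ must be the two constituents that define $q_H(\sigma)$. So $q_H(\sigma)$ can be computed on $\mathsf S$. If $R=1$, then $[\mathsf S:A]=2$ and $q_H(\sigma)=1$.

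Suppose that $R\neq1$. Then $\mathsf S$ is a finite reductive group of rank one, with Borel subgroup $AR$ and Sylow $p$-subgroup $R$. The representation $\eta$ extends over $R$ by means of $\beta$, and over the other Sylow subgroups by coprimality. Hence it has an extension $\kappa$ to the inverse image of $\mathsf S$ in $K_x^{\w}$ \cite[Corollary 11.31]{Is76}.

Over $AR$ we have $\beta=\kappa\otimes\chi$ for a character $\chi$ of $AR$. The $p$-part of $\chi$ extends to $\mathsf S$ by transfer, since $AR$ meets its other conjugates in groups of order prime to $p$. After twisting $\kappa$ we may therefore assume that $\chi$ has order prime to $p$. Since $\dim\kappa$ is a power of $p$, we may also assume that $\det\kappa$ has $p$-power order.

Now (\ref{det}) shows that $\chi$ is a power of $\mathrm{sgn}$. If $R=\mathsf U_H$, then $\chi=1$. If $R=\mathsf Z_H\neq\mathsf U_H$, the torus of $\SL_2(q)$ acts on $\mathsf U_H/R\cong\mathbb F_{q^2}$ by multiplication by squares, so $\chi$ is trivial on it. The induced representation is $\kappa\otimes\Ind_{AR}^{\mathsf S}(\chi\theta)$, and the proposition follows from the first paragraph.\EndProof

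\section{Pseudo-spherical Representations}\label{pseudo}

We call $\sigma=\sigma_\tau\otimes\theta$ \emph{pseudo-spherical} if every wall through $o$ is full. It is enough to check this for the $r$ walls of a Weyl chamber, since $W$ then fixes $\sigma$.

The fixed subgroup of $z$ in $M_+$ is $T_+$, and $A_{\ad}$ acts trivially on $T_+^{\w}$ by coprimality. So the Glauberman correspondence is a bijection $\tau\mapsto\tau^\flat$ from the stable representations to the irreducible genuine representations of $T_+^{\w}$. It is the same for every $\Gamma$ between $\langle z\rangle$ and $A_{\ad}$.

\subsection{Existence}

\begin{proposition}\label{exist}
Pseudo-spherical representations exist. If $H$ is an exceptional wall, there is one such that $R_{H_k}(\tau)\neq1$ exactly when $n_p\mid k$.
\end{proposition}

\textbf{Proof:} Let $H^1,\dots,H^r$ be the walls of a Weyl chamber at $o$. The reductive quotient at $o$ has simply-connected derived group, so the product of the groups $A_{H^i}$ injects into $A$. Hence some genuine character $\theta$ of $A^{\tm}$ is trivial on all of them. By Proposition \ref{param} it remains to find $\tau$. If $n_p=1$ the trivial representation works, so assume that $n_p>1$.

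Take $\Gamma=\langle z\rangle$ in (\ref{gammadef}). Let $T_i$ be the intersection of $T_+$ with the derived group of $L_{H^i}\cap G^\flat$. Suppose that for each $i$ we have $u_i\in U_{H^i}^\Gamma$ such that $\gamma_{u_i}$ has nonzero genuine part. In type $\SU_3$ we require the image of $u_i$ to lie outside $\mathsf Z_{H^i}$.

Since $\mathbf G^\flat_{\der}$ is simply-connected, the $T_i$ generate their direct product, and the $i$-th reflection changes only the $i$-th coordinate. So multiplication is injective on the product of the cosets $m(u_i)T_i$ in $G$. Therefore $\gamma_{u_1}\cdots\gamma_{u_r}$ has nonzero genuine part, and $\gamma_{u_1}\cdots\gamma_{u_r}e_{\tau^\flat}\neq0$ for some genuine $\tau^\flat$. Each factor commutes with $e_{\tau^\flat}$, so $\gamma_{u_i}e_{\tau^\flat}\neq0$ for all $i$. Lemma \ref{gamma} and (\ref{tri}) then give $R_{H^i}(\tau)=\mathsf U_{H^i}$.

It remains to find the elements $u_i$. For $\SL_2(E_H)$ the image of $m(u)$ in $G$ determines $u$. So there is no cancellation and any $u$ will do.

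Now consider $\SU_3$, attached to a quadratic extension $E/F$. Write the root group as $\{(x,y)\in E^2\mid y+\bar y=x\bar x\}$, and put $t(y)=\diag(y,\bar y/y,\bar y^{-1})$. The image of $m(x,y)$ in $G$ is the product of $t(y)$ and a fixed element.

Suppose that $E/F$ is unramified. Let $y_0$ be a unit of trace zero and let $\zeta\in E\smallsetminus F$ be a root of unity of order prime to $p$. Then $y_0\zeta$ has unit trace, so there is an element $u=(x,y_0\zeta)$ with $x$ a unit. If $y$ is close to $y_0\zeta$, then $y/y_0$ is an $n_p$-th power. The elements with second coordinate $y$ form one orbit under conjugation by the matrices $\diag(1,\epsilon,1)$, $\epsilon\bar\epsilon=1$. These automorphisms fix $m(0,y_0)$ by (C1). They also fix the lifts of $t(y/y_0)$, because it is an $n_p$-th power. Hence $m(x,y)$ depends only on $y$ for $y$ near $y_0\zeta$, and $\gamma_u$ has nonzero genuine part.

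Finally suppose that $E/F$ is ramified, so that $H=H^r$ is exceptional. Let $\gamma_k$ be the measure attached to $x_H(\varpi^k)$, and let $\omega$ be the quadratic character of $F^\times$ attached to $E$. Where $x\neq0$ the map $(x,y)\mapsto y$ is a submersion, so this region contributes a locally constant density to $\gamma_k$. For small $x$, continuity shows that $m(x,y)=\mathbf s(y)$, where $\mathbf s$ is a continuous section on a neighborhood of the trace-zero locus. There the image of Haar measure has density proportional to $1+\omega(y+\bar y)$. Thus $\gamma_k$ is the sum of a locally constant density and a nonzero multiple of
\[
\gamma_k'=\int\omega(y+\bar y)\,\mathbf s(y)\,dy,
\]
where the integral is over a small neighborhood stable under $1+\mathfrak p_F$. By (C2) and continuity,
\[
h(\xi_F)\gamma_k'=\omega(\xi_F)(\xi_F,\varpi)_F^k\,\gamma_k'.
\]
The element $h(\xi_F)$ is central in $T_+^{\w}$ by (C3).

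The genuine part of $\gamma_0'$ is not locally constant. So $\gamma_0e_{\tau_r}\neq0$ for infinitely many irreducible genuine representations $\tau_r$ of $T_r^{\w}$. A locally constant density kills all but finitely many of the $e_{\tau_r}$. Comparing the eigenvalues of $h(\xi_F)$, we can therefore choose $\tau_r$ with $\gamma_0e_{\tau_r}\neq0$ and $\gamma_ke_{\tau_r}=0$ for $0<k<n_p$.

Run the argument above with $\gamma_0e_{\tau_r}$ as the last factor. Then $\tau^\flat$ contains $\tau_r$. Since $\gamma_k$ commutes with $T_+^{\w}$, the operator $\tau^\flat(w(\varpi^k)^{-1}\gamma_k)$ intertwines two irreducible representations, so it is zero or invertible. For $0<k<n_p$ it kills $\tau_r$, so it is zero and $R_{H_k}(\tau)=1$. Finally, $t(\varpi_E)^{n_p}$ is central in $T^{\w}$ and shifts $k$ by $n_p$.\EndProof

\subsection{The Walls $H_k$}

Let $H$ be a wall through $o$, and put $E=E_H$. Let $\mathfrak r_H$ be the group of $y\in1+\mathfrak p_E$ such that $(y,y')_E^{Q_H}=1$ for all units $y'$. It has finite index in $1+\mathfrak p_E$ and contains $\xi_E$. By (C3), $h(y)$ is central in $T_+^{\w}$ for $y\in\mathfrak r_H$.

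\begin{lemma}\label{sl2}
Suppose that $H$ is not exceptional, and let $\tau$ be stable. Then $R_{H_k}(\tau)\neq1$ if and only if $\tau^\flat(h(y))=\varepsilon((y,\varpi_E)_E)^{kQ_H}$ for all $y\in\mathfrak r_H$.
\end{lemma}

\textbf{Proof:} If $H$ has type $\SL_2$, let $\Gamma=\langle z\rangle$. In type $\SU_3$, adjoin an element of $A_{\ad}$ that acts on $\SU_3$ as $\diag(1,\epsilon,1)$, with $\epsilon$ of order $q+1$. In both cases the fixed subgroup of the root group is $x_H(E)$. Let $u=x_H(\varpi_E^k)$. By (\ref{tri}) and Lemma \ref{gamma}, $R_{H_k}(\tau)\neq1$ exactly when $\gamma_ue_{\tau^\flat}\neq0$. By (C2) this is the non-vanishing of the operator
\[
\Sigma=\int_{1+\mathfrak p_E}\phi(y)\,dy,\qquad\phi(y)=\varepsilon((y,\varpi_E)_E)^{-kQ_H}\tau^\flat(h(y)).
\]
Take $\tau^\flat$ to be unitary. Then
\[
\Sigma^*\Sigma=\iint\phi(y)^{-1}\phi(yy')\,dy\,dy'=\iint\varepsilon((y,y')_E)^{-Q_H}\phi(y')\,dy\,dy'=\int_{\mathfrak r_H}\phi(y')\,dy'.
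\]
On $\mathfrak r_H$ the function $\phi$ is a character, so the last integral is nonzero exactly when this character is trivial.\EndProof

\begin{proposition}\label{walls}
Let $\sigma$ be pseudo-spherical; if $H$ is exceptional, choose it as in Proposition \ref{exist}. Then $H_k$ is a $\sigma$-wall if and only if $n_H\mid k$.
\end{proposition}

\textbf{Proof:} Compare the conditions of Lemma \ref{sl2} for $0$ and $k$. Since $\xi_E\in\mathfrak r_H$, we find that $R_{H_k}(\tau)\neq1$ if and only if $n_p\mid kQ_H$. For exceptional $H$ this holds by the choice of $\sigma$.

The group $A'_{H_k}$ consists of the elements
\[
w(y\varpi_E^k)w(\varpi_E^k)^{-1}=(y,\varpi_E)_E^{-kQ_H}h(y),
\]
where $y$ is a root of unity of order prime to $p$. Since $\theta$ is trivial on $A'_H$, it is trivial on $A'_{H_k}$ if and only if $n'\mid kQ_H$. Now apply Proposition \ref{param}.\EndProof

\begin{proposition}\label{su3}
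Let $\sigma$ be pseudo-spherical. If $H$ has type $\SU_3$ and $n_H$ is even, then the $\sigma$-wall $H_{n_H}$ has parameter $q$.
\end{proposition}

\textbf{Proof:} By Proposition \ref{param}(3), we must show that $H_{n_H}$ is not full. In this proof $E/F$ is the unramified quadratic extension. Since $Q_H\leq2$, we have $n_HQ_H=n$. The element $h(\varpi)^{n_H/2}$ carries $H$ to $H_{n_H}$. By (C3) it twists genuine representations of $\wt T_0$ by a character $\nu$ with
\[
\nu(t(y))=(\varpi,y)_E^{n/2}=\pm1.
\]
If $p$ is odd, then $\nu$ is nontrivial on $A_H$. So $\theta$ cannot be trivial on both $A_H$ and $A_{H_{n_H}}$.

Let $p=2$ and suppose that both walls are full. We work in the wild cover of $\SU_3\subset G^\flat$. Let $K$ be its hyperspecial subgroup at $o$, with pro-unipotent radical $K^+$. Let $\tau_1$ be a constituent of the restriction of $\tau^\flat$ to $(T\cap K^+)^{\w}$. As at the end of the proof of Proposition \ref{exist}, $\gamma_ue_{\tau^\flat}\neq0$ implies $\gamma_ue_{\tau_1}\neq0$, and similarly after twisting by $\nu$. The proof of Lemma \ref{gamma} applies to $\SU_3$, and shows that $K$ fixes both $i_{K^+}(\tau_1)$ and $i_{K^+}(\tau_1\nu)$. These representations are also fixed by $z'=\diag(1,\epsilon,1)$, where $\epsilon$ has order $q+1$.

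The character $y\mapsto\nu(t(y))$ is trivial on $F^\times$. So $\nu(t(y))=\nu_1(\bar y/y)$ for a character $\nu_1$ of the norm-one group. Thus $\nu$ is $\nu_1$ applied to the middle matrix entry, and this formula extends $\nu$ to the centralizer of $z'$. By Lemma \ref{glauberman}, the correspondents of our two representations for $\langle z'\rangle$ differ by this character.

Choose an orthonormal basis of the hermitian lattice whose third vector is the middle basis vector. Let $T'$ be the group of elements $\diag(t_1,t_2,t_3)\in K^+$ in this basis. Now apply the Glauberman correspondence for the diagonal group $\mu_{q+1}^3\subset K\langle z'\rangle$, which contains $z'$ and has fixed subgroup $T'$. We obtain irreducible representations $\pi$ and $\pi\otimes\nu_1(t_3)$ of $(T')^{\w}$. Both are invariant under the cyclic permutation of the basis, which lies in $K$. Hence
\[
\pi\cong\pi\otimes\nu_1(t_3/t_1).
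\]
The element $\diag(1,\xi_E/\bar\xi_E,\bar\xi_E/\xi_E)$ is the norm of the value of a coroot at $\xi_E$. By (C3) its lifts are central in $(T')^{\w}$. But $\nu_1(t_3/t_1)$ takes the value $(\varpi,\xi_E)_E^{n/2}=-1$ on it. This is a contradiction.\EndProof

\subsection{Descent from a Splitting Field}

So far we have controlled only the walls $H_k$. When $n$ is prime to $b$, a second construction gives information about the other walls. For $j\geq1$, let $\delta_j$ be the dilation $x\mapsto o+j(x-o)$. It takes walls of $\mathcal A$ to walls of $\mathcal A$.

\begin{proposition}\label{descent}
Let $\mathbf G$ be in Table \ref{tab} and suppose that $\gcd(n,b)=1$. There are an integer $j$ prime to $b$ and a pseudo-spherical $\sigma$ such that $\delta_j(H)$ is full for every wall $H$.
\end{proposition}

\textbf{Proof:} Let $E$ and $v_0$ be as in Lemma \ref{denominators}, and let $\Gamma=\mathrm{Gal}(E/F)$. This group is solvable of order prime to $n$. By (C5) we may regard $\wt G$ as a subgroup of the $n$-fold cover of the split group $\mathbf G(E)$, and choose the genuine character of the latter to be compatible with $\varepsilon$.

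Choose $j$ divisible by $n$ and congruent to $1$ modulo a high power of $b$. By Lemma \ref{denominators}(2), the point $v=\delta_j(v_0)=v_0+(j-1)(v_0-o)$ is special in $\mathcal A_E$. Call a wall of $\mathcal A_E$ \emph{marked} if it has an equation $\alpha(x-v)=k$ with $n\mid k$. Since $\Gamma$ fixes $o$, we have $gv-v=j(gv_0-v_0)$ for $g\in\Gamma$. So $\Gamma$ permutes the marked walls.

Let $H$ be a wall of $\mathcal A$, let $x_1\in H$, and put $x=\delta_j(x_1)$. For a root $\alpha$ of $\mathbf L_H$ we have $\alpha(x-v)=j\alpha(x_1-v_0)\in j\Z[1/b]$. If this number is an integer, it is a multiple of $j$. Thus
\begin{equation}\label{marked}
\text{every wall of $\mathbf L_H(E)$ through $x$ is marked.}
\end{equation}
Let $P$ be the parahoric subgroup of $\mathbf L_H(E)$ at $x$, and let $P^+$ be its pro-unipotent radical. The group $P$ contains $K_{\delta_jH}$.

\emph{The tame part.} Apply Propositions \ref{exist} and \ref{walls} to the tame cover of $\mathbf G(E)$, with base point $v$. They give a genuine character $\theta_E$ that is trivial on the coroot torus of every marked wall. By (\ref{marked}) and (C4), $\theta_E$ extends to a character of $P^{\tm}$ of order prime to $p$. Such a character kills the canonical lifts of the root groups. So the restriction $\theta$ of $\theta_E$ to $A^{\tm}$ is trivial on $A_{\delta_jH}$ for every $H$.

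\emph{The wild part.} If $n_p=1$, take $\tau$ to be trivial. Otherwise $p\nmid|\Gamma|$. Then $E/F$ is tame, so the $\Gamma$-fixed subgroup of a pro-unipotent radical over $E$ is the corresponding radical over $F$.

Consider the irreducible genuine representations $\tau_E$ of $\mathbf T(E)_+^{\w}$ such that $R_{H'}(\tau_E)=\mathsf U_{H'}$ for every marked wall $H'$. By Propositions \ref{exist} and \ref{walls}, applied to the wild cover, these exist, and it is enough to impose the condition on the simple walls through $v$. Such a representation is determined by its central character. By Lemma \ref{sl2}, the condition prescribes this character on a subgroup of finite index. Hence the admissible central characters form a $\Gamma$-stable coset of a finite $p$-group, and $\Gamma$ fixes one of them. We take this $\tau_E$.

Apply Lemma \ref{independence} to pass from $\tau_E$ to a representation $\tau_M$ of the wild cover of the pro-unipotent radical of $\mathbf M(E)$ at $o$. It is fixed by $\Gamma$ and by $A_{\ad}$. Its Glauberman correspondent $\tau$ is therefore a stable representation of $M_+^{\w}$.

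By Lemma \ref{independence} and (\ref{marked}), $i_{P^+}(\tau_E)$ is fixed by every root subgroup of $P$. It is also fixed by $\mathbf T(E)_0$, and hence by $P$. By Lemmas \ref{independence} and \ref{glauberman}, its Glauberman correspondent is $i(\tau_M)^*=i(\tau)=\eta_{\delta_jH}$. So $K_{\delta_jH}$ fixes $\eta_{\delta_jH}$, that is, $R_{\delta_jH}(\tau)=\mathsf U_{\delta_jH}$.

By Proposition \ref{param}, every $\delta_j(H)$ is full for $\sigma=\sigma_\tau\otimes\theta$. This includes the walls through $o$.\EndProof

\section{Local Shimura Correspondence}\label{shimura}

Let $\Lambda_n\subset T/T_0\subset\Lambda$ be the image of the group of elements of $\wt T$ that commute with the center of $\wt T_0$. This lattice depends only on $\mathbf G$ and $n$. If $\mathbf G$ splits over $F^{\ur}$, then $\lambda\mapsto\lambda(\varpi)$ identifies $X_*(\mathbf S)$ with $T/T_0$, and
\begin{equation}\label{lattice}
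\Lambda_n=X_*(\mathbf S)\cap Y_{Q,n}.
\end{equation}
Indeed, by (C3) the lifts of $\lambda(\varpi)$ are central in $\wt T$ when $\lambda\in Y_{Q,n}$. Conversely, let $E/F$ be an unramified extension splitting $\mathbf T$, and let $\lambda'\in Y$. The lifts of $N_{E/F}\lambda'(\xi_E)$ are central in $\wt T_0$, and their commutator with $\lambda(\varpi)$ is $(\xi_E,\varpi)_E^{B(\lambda',\lambda)}$.

\begin{lemma}\label{translations}
Let $\sigma=\sigma_\tau\otimes\theta$ be pseudo-spherical. Then $\Lambda_\sigma\cap(T/T_0)=\Lambda_n$. In particular, $\Lambda_\sigma=\Lambda_n$ if $\mathbf G$ is quasi-split. In general one can change $\tau$, keeping $\theta$, so that $\sigma$ is still pseudo-spherical and $\Lambda_\sigma=\Lambda_n$.
\end{lemma}

\textbf{Proof:} An element of $T$ fixes $\sigma$ if and only if it fixes the irreducible genuine representation $\tau^\flat\otimes\theta$ of $\wt T_0$. Such a representation is determined by its central character. This proves the first two assertions.

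Suppose that $\mathbf G$ is not quasi-split, and let $\nu$ run over the smooth characters of the compact group $(\mathbf G^\flat/\mathbf G^\flat_{\der})(F)$. The measures (\ref{gammadef}) for $\Gamma=\langle z\rangle$ are supported over $G^\flat_{\der}$. So replacing $\tau^\flat$ by $\tau^\flat\nu$ keeps $\sigma$ pseudo-spherical. Every element of $\Lambda$ has a representative in the normalizer $N_M(T)$. It therefore suffices to find $\nu$ such that no $g\in N_M(T)\smallsetminus T$ fixes $\tau^\flat\nu$.

Such a $g$ is not in the Levi subgroup $\mathbf G^\flat$ of $\mathbf G_{F^{\ur}}$, so it moves the restriction to $\mathbf T$ of some algebraic character of $\mathbf G^\flat$. Hence the homomorphism $\nu\mapsto({}^g\nu/\nu)|_{T_+}$ has infinite image. On the other hand, $\tau^\flat$ has finitely many conjugates under $N_M(T)$, and the center of $T_+^{\w}$ has finite index. So if $g$ fixes $\tau^\flat\nu$, then $({}^g\nu/\nu)|_{T_+}$ lies in a fixed finite set. The excluded $\nu$ thus lie in finitely many cosets of subgroups of infinite index. By Neumann's lemma such cosets do not cover a group.\EndProof

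\begin{theorem}\label{main}
There is a pseudo-spherical $\sigma$ such that $\mathcal H$ is isomorphic to the Iwahori-Hecke algebra of the group $G'$ described in Theorem \ref{mainintro}. In cases (1), (2) and (4), the translation lattice of the Iwahori-Weyl group of $G'$ is identified with $\Lambda_n$. Consequently, $\mathcal R(\wt G,\sigma)$ is equivalent to the category of smooth $G'$-representations generated by their Iwahori-fixed vectors.

In case (4), the Coxeter group $W_\sigma^\circ$ and its parameters are the same for every pseudo-spherical $\sigma$, except possibly when $G=\SU^{\ram}_{2r+1}$, or when $\mathbf G$ has type $C$ and $n\equiv2\pmod 4$.
\end{theorem}

\textbf{Proof:} Let $\sigma$ be pseudo-spherical. Then $W\subset W_\sigma^\circ$ and $W_\sigma=W\ltimes\Lambda_\sigma$. In each case below the $\sigma$-walls in each direction form an infinite arithmetic progression, so $W_\sigma^\circ$ is an affine Weyl group with finite Weyl group $W$. The lattice $\Lambda_\sigma$ lies between its coroot and coweight lattices, and $\Omega$ is the quotient of $\Lambda_\sigma$ by the former.

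Thus $\Omega$ is cyclic unless $\mathbf G$ is split of type $D$. In that case Corollary \ref{cocycle} applies, by Lemma \ref{translations} and (\ref{lattice}). So the cocycle in Theorem \ref{IM} is always trivial. It remains to match the $\sigma$-walls, their parameters and $\Lambda_\sigma$ with the corresponding data for $G'$. The equivalence of categories then follows from Theorem \ref{type} and its classical analog for $G'$.

We use one fact about affine reflection groups. If the finite Weyl group has type $B_2$ (respectively $G_2$), then the spacing of the walls in one class of directions leaves exactly two possibilities for the other class. They differ by a factor of $2$ (respectively $3$).

\emph{Cases (1) and (2).} Every wall is some $H_k$. By Proposition \ref{walls}, the $\sigma$-walls are those with $n_H\mid k$. If $H$ has type $\SL_2$, they all have parameter $q_H$. If $H$ has type $\SU_3$, the parameters alternate between $q^3$ and $q$. This follows from Proposition \ref{su3} when $n$ is even, and from $q_{H_n}=q$ when $n$ is odd.

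In case (1) these are the walls and parameters of $G_{Q,n}$. By Lemma \ref{translations} and (\ref{lattice}), the translation lattices agree as well. In case (2) we have $n_H=n$ for all $H$, so we obtain the walls of $G$, dilated by $n$, with their parameters. The coroot lattice has index at most $2$ in the coweight lattice. These two lattices belong to $\mathbf G$ and to its adjoint group, so one of these groups is $\mathbf G'$.

\emph{Case (3).} Take $\sigma$ and $j$ from Proposition \ref{descent}. In each direction, the index of the $\sigma$-walls among all walls divides $j$, and so is prime to $b$. If $W$ has two classes of reflections, then $b=2$, or $b=3$ and $W$ has type $G_2$. By the fact above, the index is the same integer $k$ in all directions. So the $\sigma$-walls are the walls $\delta_k(H)$.

If $b=2$, then $j$ and $k$ are odd. So $\delta_k(H)$ is $W_\sigma^\circ$-conjugate to the full wall $\delta_j(H)$, which is $W_{\mathrm{aff}}$-conjugate to $H$. If $b\neq2$, all walls parallel to $H$ have type $\SL_2$ and the same $q_H$. In both cases the parameter of $\delta_k(H)$ is $q_H$.

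The group $\Omega=\Lambda_\sigma/k\Lambda$ is killed by $k$. Unless $G=\SL_{r+1}(D)$, its order divides $b$, so it is trivial. The corresponding group for $\mathbf G/Z_n$ is also trivial: either $Z_n=1$, or $\mathbf G$ is unitary and the Galois group acts by inversion on a fundamental group of odd order.

Let $G=\SL_{r+1}(D)$. The walls $H_i$ have index $d$ among all walls, so Proposition \ref{walls} gives $\mathrm{lcm}(k,d)=nd$. Hence $k=n$. Identify $\Lambda$ with the vectors in $\Z^{r+1}$ of sum zero, and let $\Lambda'$ consist of those whose coordinates are all congruent modulo $n$. Then $n\Lambda\subset\Lambda_\sigma\subset\Lambda'$, and $\Lambda_\sigma$ contains $\Lambda_n=d\Lambda'$. Since $\gcd(n,d)=1$, we get $\Lambda_\sigma=\Lambda'$. So $\Omega$ is the group of rotations of the diagram of order $\gcd(n,r+1)$, as it is for $\mathbf G/Z_n$.

\emph{Case (4).} For $G=\SL_{r+1}(D)$, the group $W_\sigma^\circ$ is affine of type $A_r$, and Proposition \ref{param} shows that all parameters are $q^d$. This is as stated in the table.

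In the other rows $b$ is a prime dividing $n$. Fix $H\ni o$ and number the parallel walls by $\Z$. By Lemma \ref{denominators}(3), the $H_i$ correspond to $c\Z$ with $c$ a power of $b$. If the $\sigma$-walls correspond to $k\Z$, then Proposition \ref{walls} says that
\begin{equation}\label{lcm}
\mathrm{lcm}(k,c)=n_Hc.
\end{equation}
If $b\mid n_H$, this forces $k=n_Hc$. Then the $\sigma$-walls are exactly the $H_i$ with $n_H\mid i$. Their parameters equal $q_H$ if $H$ has type $\SL_2$, and alternate between $q^3$ and $q$ if $H$ has type $\SU_3$, by Propositions \ref{param} and \ref{su3}.

This is the configuration in the last column of Table \ref{tab}. For $\SU^{\ram}_{2r+1}$, in standard coordinates, it consists of the walls $x_i\pm x_j\in n\Z$ and $x_i\in n\Z$, with all parameters $q$. For $\Spin(V)$ with $\dim V=2r+3$, it consists of $x_i\pm x_j\in n\Z$ and $2x_i\in n\Z$, again with all parameters $q$. In the remaining rows $n_H$ does not depend on $H$, and we obtain a dilation of the configuration for $G^\flat_{\der}$.

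The condition $b\mid n_H$ fails only when $Q_H=2$ and $n\equiv2\pmod4$, so that $\mathbf G$ has type $B$ or $C$. We show that the same description can be achieved. In type $B$, the walls $x_i\pm x_j\in n\Z$ are already determined. The $\sigma$-walls $2x_i\in n\Z$ have the smaller of the two possible spacings, so there are no others.

In type $C$ we must choose $\theta$. Here $G^\flat$ is an unramified unitary group. The group $M$ is a product of $r$ copies of $D^\times$, with $D$ the quaternion division algebra, and at most one copy of $\SL_1(D)$. The inverse images of these factors commute, since each $D^\times$ lies in a perfect subgroup centralizing the other factors. Let $\Pi_i$ be a uniformizer of the $i$-th factor normalizing $T$. Let $\theta_r$ be the restriction of $\theta$ to the cover of the $r$-th factor $\mathbb F_{q^2}^\times$ of $A$.

We may twist $\theta$ by $\nu\circ\det$, for a character $\nu$ of $\mu_{q+1}$, and $\sigma$ remains pseudo-spherical. Since $n/2$ is odd, this multiplies the ratio of $\theta_r$ and its conjugate under $\Pi_r^{n/2}$ by the character $y\mapsto\nu(y/\bar y)^2$. As $q+1>2$, we can arrange that $\Pi_r^{n/2}$ does not fix $\theta_r$.

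If $k<n_Hc$, then by (\ref{lcm}) there is a $\sigma$-wall midway between $H$ and $H_{n/2}$. After conjugating by $W$, it follows that $W_\sigma$ contains $\Pi_r^{n/2}$ or $(\Pi_r\Pi_{r-1}^{-1})^{n/2}$. Neither fixes $\theta_r$, so $k=n_Hc$. If $H$ has type $\SU_3$, we may assume that $H_{n/2}=\Pi_r^{n/2}H$ and that $A_H$ projects onto the $r$-th factor. Then $\theta$ is not trivial on $A_{H_{n/2}}$. So this wall has parameter $q$, as required.

Finally, use Lemma \ref{translations} to arrange that $\Lambda_\sigma=\Lambda_n$. This changes $\tau$ only when $\mathbf G$ is not quasi-split, and then the preceding arguments place no condition on $\tau$ beyond $\sigma$ being pseudo-spherical. We must check that $\Lambda_\sigma$ belongs to a group in the stated isogeny class. For $\SL_{r+1}(F_d)$, every lattice between the coroot and coweight lattices occurs. For $\SU_{2r+1}^{\ur}$, the two end parameters differ, so $\Omega=1$. In the remaining cases there are at most two lattices, and they belong to the simply-connected and adjoint groups.\EndProof

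\textbf{Remark:} Let $F=\mathbb Q_2$ and $n=2$, and let $\mathbf G$ be split and simply-laced. Then $\mathfrak r_H=1+4\Z_2$. By Lemma \ref{sl2}, the pseudo-spherical representations are those on which every $h(y)$ with $y\in1+4\Z_2$ acts trivially. These are the representations used in \cite{K20}, so Theorem \ref{main} concerns the same Bernstein components and the same group $\mathbf G/Z_2$.

\textbf{Remark:} We close by listing the choices made. We chose the vertex $o$ and the pseudo-spherical representation $\sigma$. In general there are several choices of $\sigma$, and we do not single out a canonical one. Once $\sigma$ and an alcove are fixed, the quadratic relations determine the generators $f_s$. The elements $f_\omega$, for $\omega\in\Omega$, are then determined up to a character of $\Omega$.

\end{document}
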